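\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\title[Abstract isomorphisms between automorphism groups]
{On abstract isomorphisms between automorphism groups of fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field, $F$ an algebraically closed
extension of $k$ of finite transcendence degree $n\ge 1$, and
$G=\Aut(F/k)$. Pointwise convergence makes $G$ a locally compact group.
Its compact open subgroups are the absolute Galois groups of the
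function fields of $n$-dimensional varieties over $k$, and they generate
an open normal subgroup $G^\circ$.

For $n=1$ and in characteristic zero, Rovinsky \cite[Theorem 4.2]{R1}
proved that the continuous open automorphisms of any group between
$G^\circ$ and $G$ come from automorphisms of $F$. L\"udtke
\cite[Theorem B]{Lu} treated isomorphisms between the topological groups
$G$, again for $n=1$, in every characteristic. For $n\ge 2$, Bogomolov's
programme aims to recover a function field from its profinite Galois
group alone. This was done over $\overline{\mathbb F}_p$ in
\cite{BT,Pop}, and over any algebraically closed field in the recent
preprint \cite{OA}. In all these results the topology is part of the
data. In infinite transcendence degree, Evans and Lascar \cite{EL}
showed, under the continuum hypothesis, that every abstract automorphism
of $\Aut(\mathbb C)$ is inner.

Here we remove from Rovinsky's theorem the continuity assumption and the
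restrictions on $n$ and on the characteristic. Moreover, only one of the
two groups compared has to contain $G^\circ$. Let $F'/k'$ be a second
extension of the same kind as $F/k$. We show that {\it if
$G^\circ\subseteq H\subseteq G$, then every isomorphism of abstract
groups from $H$ onto an open subgroup of $\Aut(F'/k')$ is induced by an
isomorphism of fields $F\to F'$, unique up to a power of Frobenius}
(Theorem \ref{main}). There is a version for ground fields which are not
algebraically closed (Corollary \ref{ground}). For example, all
automorphisms of the abstract group
$\Aut(\overline{\Q(t_1,\dots,t_n)})$, $n\ge1$, are inner.

We first prove that $H$ has only one non-discrete locally compact group
topology (Theorem \ref{topology}). The use of commensurated compact
subgroups for this purpose follows Caprace, Reid and Willis \cite{CRW},
who obtained such results for certain compactly generated simple groups.
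Our groups are not even $\sigma$-compact when $k$ is uncountable. We
then recover the field by Kummer theory and the fundamental theorem of
projective geometry, as in \cite{BT,Pop}. The projective lines are found
from the action of $\PGL_2(k)$, an idea taken from \cite{R1}. None of
the reconstruction theorems above is used.

\subsection{Notations}
The fields $k\subset F$ are always as above, $p$ is their characteristic
exponent, and $\Fr$ is the automorphism $x\mapsto x^p$ (the identity in
characteristic zero). We write $\widetilde G$ for the group of
automorphisms of $F$ which map $k$ onto itself, and $U_L=\Aut(F/L)$ for
a subfield $L$. Symbols with a prime refer to $F'/k'$, where
$1\le n'<\infty$. We fix a prime number $\ell\ne p,p'$.

The perfect closure of $k(x_1,\dots,x_r)$ in $F$ is denoted by
$k\langle x_1,\dots,x_r\rangle$. Such a field $L$ is called a
{\sl function field} if $F$ is algebraic over it. A {\sl model} of $L$
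is a normal projective variety $X$ over $k$ such that $L$ is the perfect
closure of $k(X)$. A prime divisor $D$ on $X$ defines a valuation $v_D$
of $L$ with value group $\Z[1/p]$. We abbreviate $L^\times/L^{\times m}$
to $L^\times/m$.

We put $[g,u]=gug^{-1}u^{-1}$. A subgroup $W$ is {\sl commensurated} by
a group $H$ if $[W:W\cap hWh^{-1}]$ is finite for all $h\in H$.
Topological groups are Hausdorff. ``Almost all'' means all but finitely
many.

\section{Galois and Kummer correspondences}
The map $L\mapsto U_L$ is a bijection from the function fields to the
compact open subgroups of $G$. One has $N_G(U_L)/U_L=\Aut(L/k)$, and the
$\ell$-cohomological dimension of $U_L$ is $n$; see \cite[\S3]{Lu}. By
the Artin--Schreier theorem, $G$ is torsion-free.

If an element of $\Aut(L/k)$ is a product of elements of finite order,
then all its extensions to $F$ lie in $G^\circ$. This applies to the
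elements of $\PGL_{n+1}(k)$ acting on $k\langle x_1,\dots,x_n\rangle$,
for any transcendence basis $x_1,\dots,x_n$. In particular,
$F^{G^\circ}=k$.

\begin{prop}[\cite{R2}, Theorem 2.9 and Appendix B] \label{topsimple}
Every non-trivial closed subgroup of $G$ normalized by $G^\circ$
contains $G^\circ$. \qed
\end{prop}

Fix a compatible system of primitive $\ell^m$-th roots of unity in $k$,
and one in $k'$. For a function field $L$, Kummer theory gives
$$\widehat L:=\varprojlim L^\times/\ell^m=\Hom_{\rm cont}(U_L,\Z_\ell),
\qquad L^\times/\ell=\Hom_{\rm cont}(U_L,\Z/\ell).$$
For $L\subseteq M$ the map $\widehat L\to\widehat M$ is injective. The
union $\widehat F$ of all $\widehat L$ is a $\Q_\ell$-vector space with
an action of $G$. Denote by $[x]\in\widehat F$ the class of
$x\in F^\times$. For a prime divisor $D$ on a model of $L$, the
valuation $v_D$ extends to a linear form $\widehat L\to\Z_\ell$. Hence
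$x\mapsto[x]$ embeds $F^\times/k^\times$ in $\widehat F$. For a fixed
model and a fixed $\xi\in\widehat L$ the numbers $v_D(\xi)$ {\sl tend to
zero}: for each $m$, almost all of them are divisible by $\ell^m$.

Comparing coefficients, one sees that for $\tau\in\widetilde G$ and
$x\in F-k$
\begin{equation}\label{fix}
\tau x\in k^\times x\quad\mbox{and}\quad\tau(x+1)\in k^\times(x+1)
\quad\Longrightarrow\quad\tau x=x.
\end{equation}

\begin{lemma}\label{central}
The centralizer of $G^\circ$ in $\widetilde G$ is $\Fr^\Z$.
\end{lemma}
\begin{proof}
An element $\tau$ of the centralizer preserves every function field $L$.
If $\tau$ acts on the roots of unity of $\ell$-power order through
$\epsilon\in\Z_\ell^\times$, then $[\tau x]=\epsilon[x]$ for all
$x\in F^\times$. Thus $v_D\circ\tau=\epsilon v_D$ on $L$. Both $v_D$ and
$v_D\circ\tau$ are valuations with value group $\Z[1/p]$, so
$\epsilon\in p^\Z$. After multiplying $\tau$ by a power of $\Fr$ we have
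$\epsilon=1$, and then $\tau=1$ by (\ref{fix}).
\end{proof}

\begin{lemma}\label{fibres}
Let $L$ be a function field and let $x,y\in L-k$ be distinct. Then the
map $k\to L^\times/\ell$, $a\mapsto(y-a)/(x-a)$, has finite fibres.
\end{lemma}
\begin{proof}
Complete $x=x_1$ to a transcendence basis $x_1,\dots,x_n$ of $L$, and
take a model $X$ finite over the corresponding $\PP^n$. The separable
part of $k(X)/k(\PP^n)$ is unramified over almost all hyperplanes $x=a$.
So for almost all $a$ there is a prime divisor $D_a$ on $X$ such that
$v_{D_a}(x-a)$ is a power of $p$. These divisors are distinct. Given
$f\in L^\times$, for almost all $a$ the functions $f$ and $y-x$, and
hence $y-a$, are units along $D_a$. For such $a$ the classes of $f$ and
$(y-a)/(x-a)$ are different.
\end{proof}

In particular, $L^\times/\ell$ has dimension $|k|$. As a coset of $U_L$
is determined by the images of finitely many elements of $F$, we get
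\begin{equation}\label{card}
|U_L|\ge 2^{|k|},\qquad [G:U_L]\le|k|.
\end{equation}

\section{Inertia subgroups and commensurated subgroups}
The goal of this section is to show that infinite compact subgroups
commensurated by $G^\circ$ are open. We begin with two known facts on
profinite groups (cf.\ \cite{W2} and \cite{CRW}, respectively), for
which we include proofs.

\begin{lemma}\label{lang}
Let $\alpha$ be a continuous automorphism of a profinite group $\Gamma$
which preserves no proper open normal subgroup. Then the map
$u\mapsto\alpha(u)u^{-1}$ is surjective.
\end{lemma}
\begin{proof}
Fix $a\in\Gamma$ and an open normal subgroup $N_0$. The subgroups
$N_{j+1}=N_0\alpha^{-1}(N_j)$ form an increasing chain, which stabilizes
at some $N_m\supseteq\alpha^{-1}(N_m)$. Comparing indices, we see that
$N_m$ is $\alpha$-stable, so $N_m=\Gamma$.

Using the Haar probability measure of $N_0$, define an operator on the
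real functions on $\Gamma/N_0$ by
$$(Tf)(u)=\int_{N_0}f(a^{-1}\alpha(uw))\,dw.$$
It fixes the constants and sends functions on $\Gamma/N_j$ to functions
on $\Gamma/N_{j+1}$. So its trace is $1$, and its matrix has a non-zero
diagonal entry. This means that $\alpha(u)u^{-1}\in aN_0$ for some $u$.
Thus the image of our map is dense, and it is also compact.
\end{proof}

\begin{lemma}\label{core}
If a closed subgroup $W$ of a profinite group $\Gamma$ is commensurated
by $\Gamma$, then $\bigcap_{u\in\Gamma}uWu^{-1}$ has finite index in $W$.
\end{lemma}
\begin{proof}
The function $\delta(u)=[W:W\cap uWu^{-1}]$ is the supremum of the
locally constant functions $[W:W\cap uWNu^{-1}]$, where $N$ is open and
normal in $\Gamma$. By Baire's theorem, $\delta$ is bounded on a
non-empty open set $O$. Let $u_0$ maximize $\delta$ on $O$, and put
$W_0=W\cap u_0Wu_0^{-1}$. Choose $N$ such that $Nu_0\subseteq O$ and
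$W\cap u_0WNu_0^{-1}=W_0$. For $u\in Nu_0$ we have
$W\cap uWu^{-1}\subseteq W_0$, and maximality forces equality. So
$\bigcap_{u\in Nu_0}uWu^{-1}$ contains $W_0$ and is commensurable with
$W$. The group in the statement is an intersection of finitely many of
its conjugates.
\end{proof}

Until the end of \S4 we fix a transcendence basis $x=x_1,x_2,\dots,x_n$
of $F$ over $k$, and put $k_1=k(x_2,\dots,x_n)$ and $U=U_{k_1(x)}$.

\begin{lemma}\label{omega}
There are a closed normal subgroup $I$ of $U$ and a non-empty open
subset $\Omega$ of $G^\circ$ such that
\begin{enumerate}
\item $U=I_0I_1\cdots I_n$, where each $I_j$ is normal in $U$ and
conjugate to $I$ in $G^\circ$;
\item every $g\in\Omega$ normalizes $I$, and $I=\{[g,u]\mid u\in I\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal V$ be the set of proper valuation rings of $F$ containing
$k_1[x]$. These are the ones lying above the prime divisors of $\PP^n$
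whose equation involves $x$. Let $I$ be the closed subgroup generated by
the inertia groups $I_v\subset U$, $v\in\mathcal V$. Permutations of the
homogeneous coordinates give conjugates $I_0,\dots,I_n$ of $I$, one for
each coordinate. Their product is a closed normal subgroup of $U$
containing the inertia groups above all prime divisors of $\PP^n$. It
equals $U$, by purity of the branch locus and because $\PP^n$ is simply
connected. This proves (1).

If $p=1$, put $P(T)=T$ and $Q(T)=T+1$. If $p>1$, put $q=p^2$, choose
$c\in\mathbb F_q-\{0,1\}$, and put $P(T)=T^q-T$ and $Q(T)=T^q-cT$. The set
$$\Omega=\{g\in U_{k_1}\mid P(gx)=Q(x)\}$$
is open and non-empty. For a non-constant $f\in k[T]$ choose
$g_f\in U_{k_1}$ with $g_fx=f(x)$. The class of $g_f$ in $G/G^\circ$
depends only on $f$, is anti-multiplicative under composition, and is
trivial if $\deg f=1$. For $p>1$ we have $Q(T)=b^qP(T/b)$, where
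$b^{q-1}=c$. So in both cases $g_P$ and $g_Q$ have the same class. As
$gg_Px=g_Qx$ for $g\in\Omega$, it follows that $\Omega\subset G^\circ$.

Let $g\in\Omega$. The rings $k_1[x]$ and $k_1[gx]$ are both finite and
\'etale over $k_1[Q(x)]$. Hence $\mathcal V$ and the groups $I_v$ do not
change when $x$ is replaced by $Q(x)$ or by $gx$. So
$g\mathcal V=\mathcal V$ and $gI_vg^{-1}=I_{gv}$, and $g$ normalizes
$I$. By Lemma \ref{lang}, it remains to exclude a proper open normal
subgroup $I^*$ of $I$ normalized by $g$.

Given such $I^*$, choose an open normal subgroup $U_1$ of $U$ with
$U_1\cap I\subseteq I^*$. Then $U_1$ normalizes $I^*$, since
$[U_1,I]\subseteq U_1\cap I$. The set of $v\in\mathcal V$ with
$I_v\not\subseteq I^*$ is non-empty and stable under the group
$\Delta\subseteq U_{k_1}$ generated by $g$ and $U_1$. These $v$ ramify
in $F^{U_1}$, so the prime divisors below them form a finite set. We
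claim that $\Delta$ contains elements sending $x$ to $x+a$ for
infinitely many $a\in k$. This finite set of divisors is then stable
under infinitely many translations in $x$. Their equations therefore do
not involve $x$, which is a contradiction.

For $p=1$ the powers of $g$ prove the claim. Let $p>1$. The
$\mathbb F_q$-linear polynomials over $\mathbb F_q$ form, under
composition, a commutative polynomial ring $\mathbb F_q[\tau]$, where
$\tau=T^q$. In this ring $P=\tau-1$ and $Q=\tau-c$ are coprime. So
$y=g^mx$ satisfies $P^m(y)=Q^m(x)$, and $RP^m+SQ^m=1$ for some
$R,S\in\mathbb F_q[\tau]$. For $s=R(x)+S(y)$ we find $x=P^m(s)$ and
$y=Q^m(s)$. Thus $k_1(x,y)=k_1(s)$ is a Galois extension of $k_1(y)$ of
degree $q^m$, whose group acts on $x$ by $q^m$ distinct translations
with constants in $k$. The subgroup $g^mU_1g^{-m}$ of $U_{k_1(y)}$
realizes at least $q^m/[U:U_1]$ of them. As $m\ge1$ is arbitrary, the
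claim follows.
\end{proof}

\begin{lemma}\label{normal}
Every non-trivial subgroup $N$ of $G$ normalized by $G^\circ$ contains
$G^\circ$.
\end{lemma}
\begin{proof}
By Proposition \ref{topsimple}, the closure of $N$ contains $G^\circ$.
So $N$ meets $\Omega$. By Lemma \ref{omega}, it contains $I$, and then
$U$. Thus $N$ is open, and hence closed.
\end{proof}

\begin{prop}\label{comm}
Every infinite compact subgroup $W$ of $G$ commensurated by $G^\circ$ is
open.
\end{prop}
\begin{proof}
By Lemma \ref{core}, applied to $W\cap U$, we may assume that $W$ is a
normal subgroup of $U$. Let $Z$ be the set of $g\in G^\circ$ such that
$[g,u]\in W$ for all $u$ in some neighbourhood of $1$. Each
$G^\circ$-conjugate of $W$ coincides with $W$ near $1$, and $[g,u]$
tends to $1$ with $u$. So $Z$ is stable under conjugation, and the
identities
$$[gh,u]=g[h,u]g^{-1}[g,u],\qquad[g^{-1},u]=g^{-1}[g,u]^{-1}g$$
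show that it is a subgroup. It contains $W$, so $Z=G^\circ$ by
Lemma \ref{normal}.

Take $g\in\Omega$. There is an open subgroup $I^*$ of $I$ with
$[g,u]\in W$ for all $u\in I^*$. The action $u*a=gug^{-1}au^{-1}$ of $I$
on itself is transitive by Lemma \ref{omega}. So $I^*$ has finitely many
orbits, and these are compact, hence open. The orbit of $1$ lies in $W$.
Therefore $W\cap I$ has finite index in $I$. As $W$ is commensurated,
each $I_j$ has finite image in $U/W$, and so $U/W$ is finite.
\end{proof}

\section{Locally compact topologies on subgroups of $G$}
Put $d(g)=[U:U\cap gUg^{-1}]$. Then $d(gh)\le d(g)d(h)$. By M\"oller's
formula \cite{Mo}, the limit $s(g)=\lim_m d(g^m)^{1/m}$ is the scale of
$g^{-1}$ in the sense of Willis. By \cite{W1}, $s$ is therefore a
locally constant function on $G$ with positive integer values. From the
definition, $s(g^m)=s(g)^m$ for $m\ge1$, and $s(gh)\le s(g)s(h)$ if $g$
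and $h$ commute.

\begin{lemma}\label{scale}
If a subgroup $V$ of $G$ is abstractly isomorphic to a profinite group,
then the closure of $V$ does not contain $G^\circ$.
\end{lemma}
\begin{proof}
Each element of a profinite group is a product of two commuting
elements, one having $3^m$-th roots and the other $2^m$-th roots for all
$m$. So $s=1$ on $V$, and hence on its closure. It is enough to find
$g\in G^\circ$ with $s(g)>1$.

Let $\iota\in U_{k_1}$ send $x$ to $1-x$; then $\iota\in G^\circ$. Let
$v:F^\times\to\Q$ be a valuation trivial on $k_1$ with $v(x)=1$. For
$z=x^\ell(1-x)$ we have $v(z)=\ell$ and $v(\iota z)=1$. So the
valuations $v\circ\iota$ and $v/\ell$ agree on $k_1(z)$, and
$v\circ\iota\circ u=v/\ell$ for some $u\in U_{k_1(z)}$. The element
$g=\iota u\in G^\circ$ satisfies $v(g^mx)=\ell^{-m}$. Hence $g^mx$ has
degree at least $\ell^m$ over $F^U$, and $s(g)\ge\ell$.
\end{proof}

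\begin{theorem}\label{topology}
Let $G^\circ\subseteq H\subseteq G$. Then every non-discrete locally
compact group topology $\mathcal T$ on $H$ coincides with the topology
induced from $G$.
\end{theorem}
\begin{proof}
Suppose that the identity component $C$ of $(H,\mathcal T)$ is
non-trivial. By Lemma \ref{normal}, $C$ and all its non-trivial normal
subgroups contain the non-abelian simple group $G^\circ$. By the
Gleason--Yamabe theorem \cite{MZ}, $C$ has arbitrarily small compact
normal subgroups with Lie quotient, so $C$ is itself a Lie group. It is
semisimple with trivial centre, and thus contains a circle. This is
impossible, since $G$ is torsion-free. So $\mathcal T$ is totally
disconnected, and $(H,\mathcal T)$ has an infinite profinite open
subgroup $V$.

Consider the closure of the diagonal in $H\times(H,\mathcal T)$. The
elements $h$ such that $(h,1)$ lies in this closure form a normal
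subgroup of $H$, contained in the closure of $V$ in $G$. By Lemmas
\ref{normal} and \ref{scale} this subgroup is trivial, so the diagonal
is closed. Consequently $W=U\cap V$ is compact in both topologies, and
they agree on it. The group $W$ is commensurated by $H$, since $U$ and
$V$ are. Using Lemma \ref{core}, replace $W$ by a closed subgroup of
finite index which is normal in $V$.

If $\Pi=V/W$ is finite, then $W$ is infinite. By Proposition \ref{comm}
it is then open in both topologies, and we are done. Suppose that $\Pi$
is infinite, and let $\mu$ be the number of its open subgroups. An
infinite profinite group of weight $\mu$ has $2^\mu$ elements, so
(\ref{card}) gives
$$\mu<2^\mu=|\Pi|\le|k|.$$
We obtain a contradiction in each of the two possible cases.

{\sl The group $W$ is infinite.} Then $W=U_L$ for a function field $L$,
by Proposition \ref{comm}. The group $\Pi$ acts faithfully on $L$, and
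it acts with open stabilizers on
$L^\times/\ell=\Hom_{\rm cont}(W,\Z/\ell)$. Let $z\in L-k$. Since
$\mu<|k|$, some open subgroup of $\Pi$ fixes the classes of $z-a$ for
infinitely many $a\in k$. By Lemma \ref{fibres} it fixes $z$. Applying
this to finitely many generators of $L$, we find an open subgroup of
$\Pi$ acting trivially on $L$, which is absurd.

{\sl The group $W$ is finite.} Then $W=1$ and $V=\Pi$. Conjugation by an
element of $H$ gives a continuous homomorphism from an open subgroup of
$V$ to $V$. There are at most $\mu\cdot(2^\mu)^\mu=2^\mu<|H|$ such
homomorphisms. So the normal subgroup of $H$ formed by the elements which
centralize some open subgroup of $V$ is non-trivial, and it contains
$G^\circ$. Choose elements $h_i\ne1$, $i<\mu$, one in each open subgroup
of $V$. Every element of $G^\circ$ commutes with some $h_i$.

Choose $z_i\in F$ with $h_iz_i\ne z_i$, and let $M$ be generated over
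$F^U$ by all $z_i$ and $h_iz_i$. If $L\subseteq M$ is a function field,
then $M$ is a directed union of at most $\mu$ finite extensions of $L$.
So the kernel of $L^\times/\ell\to M^\times/\ell$ has at most $\mu$
elements. By Lemma \ref{fibres}, for each $i$ the functions
$(h_iz_i-a)/(z_i-a)$, $a\in k$, have $|k|>\mu$ distinct classes in
$M^\times/\ell$. By transfinite induction choose $a_i\in k$ such that
the classes of $f_i=(h_iz_i-a_i)/(z_i-a_i)$ are linearly independent.
By Kummer theory, some $u\in U_M\subset G^\circ$ moves the $\ell$-th
roots of every $f_i$. But $u$ commutes with some $h_i$. If
$r^\ell=z_i-a_i$, then $u$ multiplies $r$ and $h_ir$ by the same root of
unity. So it fixes the root $h_ir/r$ of $f_i$, a contradiction.
\end{proof}

\section{Projective lines in Kummer groups}
We need a way to pass from invariant Kummer classes to invariant
functions. The last part of the following proof is the usual argument
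for maps with infinitely many invariant hypersurfaces, cf.\
\cite{Ca,BMT}.

\begin{lemma}\label{invariants}
Let $L$ be a function field such that every non-trivial element of
$L^\times/\ell$ has an infinite orbit under $\Aut(L/k)$. Let $J$ be a
finitely generated subgroup of $\Aut(L/k)$ such that the $\Z_\ell$-module
$\widehat L^J$ has infinite rank. Then $L^J\ne k$.
\end{lemma}
\begin{proof}
Let $X$ be a model of $L$, and let $X\dashrightarrow A$ be the universal
rational map to an abelian variety. The divisor class group $\Cl(X)$ is
an extension of a finitely generated group by the group of $k$-points of
the dual of $A$; see \cite[Chapters IV, VI]{La} and \cite{LN}. The
classes in $L^\times/\ell=k(X)^\times/\ell$ unramified at all divisorial
valuations of $L/k$ form a subgroup stable under $\Aut(L/k)$. It embeds
in the finite group $\Cl(X)[\ell]$, so it is trivial. If $A\ne0$, an
isogeny $A_1\to A$ of degree $\ell$ would give a non-trivial element of
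this subgroup: its pull-back to $k(X)$ is non-trivial by the universal
property, and unramified because $A$ is proper. So $A=0$, and $\Cl(X)$
is finitely generated. The map $\xi\mapsto(v_D(\xi))_{D\subset X}$ is
then injective on $\widehat L$, as its kernel is the Tate module of
$\Cl(X)$.

Let $\gamma$ run over a finite set of generators of $J$. Each $\gamma$
maps $k(X)$ into a finite purely inseparable extension of $k(X)$, and a
generically finite rational map contracts only finitely many divisors.
So there is a finite set $S$ of prime divisors of $X$ such that for
$D\notin S$ we have $v_D\circ\gamma=p^{e(\gamma,D)}v_{D^\gamma}$, with a
prime divisor $D^\gamma$ of $X$ and an integer $e(\gamma,D)$. Let
$\mathcal E$ be the group of divisors $\sum m_DD$ with coefficients in
$\Z[1/p]$ such that
\begin{equation}\label{inv}
m_D=p^{e(\gamma,D)}m_{D^\gamma}\quad
\mbox{for all $\gamma$ and all $D\notin S$}.
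\end{equation}

If $\xi\in\widehat L^J$, the numbers $v_D(\xi)$ satisfy (\ref{inv}),
though infinitely many of them may be non-zero. They tend to zero, so for
$0\ne c\in\Z_\ell$ the sum
$$\sum_{D:\ v_D(\xi)\in p^\Z c}c^{-1}v_D(\xi)\,D$$
is finite, and it belongs to $\mathcal E$. If $\mathcal E$ had finite
rank, all $\xi\in\widehat L^J$ would thus be supported on one finite set
of divisors, and $\widehat L^J$ would have finite rank. So $\mathcal E$
has infinite rank, and so has the group of $f\in L^\times/k^\times$ with
divisor in $\mathcal E$. For such $f$ the divisors of all $\gamma f/f$
are supported on $S$. Hence $(L^\times/k^\times)^J$ has infinite rank.

Take $f_0,\dots,f_n\in L^\times$ representing independent elements of
this group. The monomials in the $f_i$ are eigenvectors of $J$, and they
are linearly dependent over $k$. So two distinct monomials have the same
character. Their ratio lies in $L^J-k$.
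\end{proof}

In the rest of this section $G^\circ\subseteq H\subseteq G$, and
$\lambda$ is an isomorphism of topological groups from $H$ onto an open
subgroup of $G'$. For each function field $L$ we have
$\lambda(U_L)=U_{L'}$ for a function field $L'\subset F'$. Comparing
cohomological dimensions gives $n=n'$. The maps
$\xi\mapsto\xi\circ\lambda^{-1}$ identify $\widehat L$ with
$\widehat{L'}$, and define a $\Q_\ell$-linear isomorphism
$$\Theta:\widehat F\longrightarrow\widehat{F'},\qquad
\Theta(h\xi)=\lambda(h)\Theta(\xi)\quad(h\in H).$$
It respects corestrictions and cup products. The subgroup of
$\Aut(L/k)$ generated by the elements of finite order acts on $L'$
through $\lambda$, and $\Theta$ is equivariant for this action.

\begin{prop}\label{lines}
For each $x\in F-k$ there are $y\in F'-k'$, $c\in\Q_\ell^\times$ and a
bijection $a\mapsto a'$ from $k$ to $k'$ such that
\begin{equation}\label{line}
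\Theta[x-a]=c\,[y-a']\quad\mbox{for all $a\in k$}.
\end{equation}
If $n=1$, then in addition $\lambda(U_{k(x)})=U_{k'(y)}$. If $p>1$, then
$p'=p$.
\end{prop}
\begin{proof}
Complete $x=x_1$ to a transcendence basis. Put
$L=k\langle x_1,\dots,x_n\rangle$ and $K=k\langle x\rangle$. By unique
factorization, $L^\times$ is the product of $K^\times$ and the free
$\Z[1/p]$-module on the prime divisors of $\mathbb A^{n-1}_{k(x)}$. So
the completion $\widehat K$ of $K^\times$ is the submodule of
$\widehat L$ on which the valuations of all these divisors vanish. It
has infinite rank, and the classes $[x-a]$ span a dense submodule of it.

Let $J\subset\Aut(L/K)$ be generated by the dilations $x_i\mapsto xx_i$
and $x_i-1\mapsto x(x_i-1)$ for $2\le i\le n$, each fixing the other
coordinates. Each generator is a product of two involutions. A prime
divisor of $\mathbb A^{n-1}_{k(x)}$ with finite $J$-orbit would have to
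be a hyperplane $x_i=0$, since the dilations of the first kind generate
a Zariski dense subgroup of the diagonal torus. Likewise it would have
to be a hyperplane $x_j=1$. So all orbits are infinite. As the numbers
$v_D(\xi)$ tend to zero, we conclude that $\widehat L^J=\widehat K$.

A non-trivial element of $L^\times/\ell$ has a non-zero divisor modulo
$\ell$ on $\PP^n$, so its orbit under $\PGL_{n+1}(k)$ is infinite. The
same is then true in $L'^\times/\ell$. Lemma \ref{invariants}, applied
to $L'$, shows that $K':=(L')^J$ is different from $k'$. By (\ref{fix}),
an element $z\in L'-k'$ lies in $K'$ if and only if $[z]$ and $[z+1]$
lie in $\Theta(\widehat K)$. Let $\Gamma=\PGL_2(k)$ act on $L$ through
the coordinate $x$, fixing $x_2,\dots,x_n$. It preserves $\widehat K$,
and therefore $K'$. Its action on $K'$ is non-trivial, as
$\widehat K^\Gamma=0$.

The transcendence degree of $K'$ over $k'$ is one. Indeed, suppose that
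a transcendence basis $y_1,\dots,y_n$ of $L'$ has $y_1,y_2\in K'$. For a
general point $(b_1,\dots,b_n)\in k'^n$, the field $L'$ embeds in the
perfect closure of $k'((y_1-b_1))\cdots((y_n-b_n))$. There the cup
product of $y_1-b_1$ and $y_2-b_2$ modulo $\ell$ is non-zero. But cup
products of classes from $\widehat K$ vanish, since $K$ has
cohomological dimension one.

Thus $K'$ is the perfect closure of $k'(C)$ for a smooth projective
curve $C$. The group $\Aut(K'/k')$ is an extension of a subgroup of $\Z$
by $\Aut(C)$, because each automorphism takes $k'(C)$ to one of its
Frobenius twists (cf.\ \cite[\S3]{Lu}). So the infinite simple group
$\Gamma$ embeds in $\Aut(C)$. In positive genus $\Aut(C)$ has an abelian
subgroup of finite index, so $C\cong\PP^1_{k'}$. If $p>1$, then
$\PGL_2(k')$ contains $(\Z/p)^3$, which forces $p'=p$.

The stabilizer of $\infty\in\PP^1(k)$ in $\Gamma$ is solvable, and has
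no proper subgroup of finite index since it is generated by conjugates
of $k^\times$. Its Zariski closure in $\PGL_2(k')$ is thus connected and
solvable, and fixes a point of $C$. This gives a $\Gamma$-equivariant
map $a\mapsto a'$ from $\PP^1(k)$ to $C(k')$. It is not constant, as
$\Gamma$ is not solvable, and so it is injective by double transitivity.
Identify $C$ with $\PP^1_{k'}$ by a coordinate $y$ with divisor
$(0')-(\infty')$. The diagonal torus of $\Gamma$ fixes $[y]$, and its
invariants in $\widehat K$ are $\Z_\ell[x]$. So $\Theta[x]=c[y]$ with
$c\in\Q_\ell^\times$. Applying the translations in $\Gamma$, we get
(\ref{line}).

Suppose that $b\in k'$ is not of the form $a'$. Take a prime divisor $D$
on a model of $L'$ with $v_D(y-b)>0$. The linear form $v_D$ vanishes on
all $\Theta[x-a]$, hence on $\Theta(\widehat K)$. But this module
contains $[y-b]$, a contradiction. So $a\mapsto a'$ is bijective.
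Finally, if $n=1$ then $J=1$ and $L'=K'=k'\langle y\rangle$.
\end{proof}

\begin{lemma}\label{constant}
In Proposition \ref{lines} one can take the same $c$ for all $x$.
\end{lemma}
\begin{proof}
Let $n\ge2$. Two algebraically independent elements of $F$ are
interchanged by an element of $G^\circ$, so $G^\circ$ is transitive on
$F-k$. It remains to note that (\ref{line}) implies
$\Theta[gx-a]=c[\lambda(g)y-a']$ for $g\in G^\circ$.

Let $n=1$. Replacing $y$ by a Frobenius twist multiplies $c$ by an
arbitrary power of $p'$. So, given two triples $(x_i,y_i,c_i)$, $i=1,2$,
as in the proposition, we have to show that $c_1/c_2\in p'^\Z$. Put
$M=k\langle x_1,x_2\rangle$; then $M'=k'\langle y_1,y_2\rangle$, and
$$[M:k\langle x_2\rangle]=[M':k'\langle y_2\rangle]=:m.$$
Regard $x_1,x_2$ as maps to $\PP^1$ from the smooth projective curve
with field of functions $k(x_1,x_2)$. Let $e$ be the inseparable degree
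of $x_1$, and put $E_b=e^{-1}x_{1*}x_2^*(b)$. For $b\in k$, the norm of
$x_2-b$ from $M$ to $k\langle x_1\rangle$ has divisor $E_b-E_\infty$,
and $\deg E_b\in p^\Z m$. Define $E'_b$ in the same way from $y_1,y_2$.

Let $j_i:\PP^1(k)\to\PP^1(k')$ be the bijection attached to $x_i$, with
$j_i(\infty)=\infty$. The norm induces the corestriction, and so it
commutes with $\Theta$. Hence
$$c_1\,j_1(E_b-E_\infty)=c_2\,(E'_{j_2(b)}-E'_\infty).$$
Thus $c_1j_1(E_b)-c_2E'_{j_2(b)}$ does not depend on $b\in k$. A given
point lies in the support of $j_1(E_b)$ or of $E'_{j_2(b)}$ for only
finitely many $b$, so this divisor is zero. Taking degrees, we get
$c_1/c_2\in p^\Z p'^\Z=p'^\Z$.
\end{proof}

\section{Isomorphisms of groups containing $G^\circ$}
\begin{theorem}\label{main}
Let $F/k$ and $F'/k'$ be extensions of algebraically closed fields, of
finite non-zero transcendence degrees and of arbitrary characteristics.
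Let $G^\circ\subseteq H\subseteq G$, let $H'$ be an open subgroup of
$G'$, and let $\lambda:H\to H'$ be an isomorphism of abstract groups.
Then there is an isomorphism of fields $\sigma:F\to F'$ such that
$\sigma(k)=k'$ and
$$\lambda(h)=\sigma h\sigma^{-1}\quad\mbox{for all $h\in H$}.$$
It is unique up to a power of $\Fr$. In particular, $H'$ contains
$G'^\circ$, and the group of all automorphisms of the abstract group $H$
is $N_{\Aut(F)}(H)/\Fr^\Z$. For $H=G$ and for $H=G^\circ$ this group is
$\widetilde G/\Fr^\Z$.
\end{theorem}
\begin{proof}
By Theorem \ref{topology}, $\lambda$ is a homeomorphism, so the results
of \S5 apply. By Proposition \ref{lines} and Lemma \ref{constant}, the
map $c^{-1}\Theta$ restricts to an injective homomorphism
$$\theta:F^\times/k^\times\longrightarrow F'^\times/k'^\times.$$
Regard these groups as projective spaces over $k$ and $k'$. By
(\ref{line}), $\theta$ maps each line through $1$ onto a line. Being
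multiplicative, it maps every line onto a line. So its image is the
projectivization of a $k'$-subspace $E\subseteq F'$. The fundamental
theorem of projective geometry \cite[Chapter III]{Ba} says that $\theta$
is induced by a bijection $\sigma:F\to E$, semilinear with respect to an
isomorphism $k\to k'$ and unique up to a scalar. Normalize it by
$\sigma(1)=1$.

For $z\in F^\times$ the semilinear map $x\mapsto\sigma(zx)/\sigma(z)$
also induces $\theta$ and sends $1$ to $1$, so it equals $\sigma$. Thus
$\sigma$ is an embedding of fields with $\sigma(k)=k'$. Its image is
algebraically closed and has transcendence degree $n=n'$ over $k'$, so
$E=F'$. For $h\in H$ the automorphisms $\lambda(h)$ and
$\sigma h\sigma^{-1}$ agree on $F'^\times/k'^\times$, and they are equal
by (\ref{fix}).

Uniqueness follows from Lemma \ref{central}. The normalizer of $H$ in
$\Aut(F)$ lies in $\widetilde G$ because $F^H=k$, and $\widetilde G$
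normalizes $G$ and $G^\circ$. This gives the remaining assertions.
\end{proof}

The groups may also be allowed to move the constants.

\begin{theorem}\label{semilinear}
Let $G^\circ\subseteq H\subseteq\widetilde G$ and
$G'^\circ\subseteq H'\subseteq\widetilde G'$. Every isomorphism of
abstract groups $\lambda:H\to H'$ has the form
$\lambda(h)=\nu(h)\,\sigma h\sigma^{-1}$, where $\sigma:F\to F'$ is an
isomorphism of fields with $\sigma(k)=k'$, and $\nu:H\to\Fr^\Z$ is a
homomorphism trivial on $G^\circ$. In characteristic zero $\nu=1$.
\end{theorem}
\begin{proof}
A normal subgroup of $H$ which meets $G^\circ$ non-trivially contains
it, by Lemma \ref{normal}. Any other normal subgroup centralizes
$G^\circ$, and is abelian by Lemma \ref{central}. So $G^\circ$ is the
smallest non-abelian normal subgroup of $H$, and
$\lambda(G^\circ)=G'^\circ$. Let $\sigma$ be given by Theorem \ref{main}
for $\lambda|_{G^\circ}$. Then $\nu(h)=\lambda(h)\sigma h^{-1}\sigma^{-1}$
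centralizes $G'^\circ$, so it lies in the central subgroup $\Fr^\Z$.
Hence $\nu$ is a homomorphism.
\end{proof}

\begin{cor}\label{ground}
Let $F$ and $F'$ be algebraically closed fields of finite non-zero
transcendence degrees over perfect subfields $k_0$ and $k_0'$. The
abstract groups $\Aut(F/k_0)$ and $\Aut(F'/k'_0)$ are isomorphic if and
only if the pairs $(F,k_0)$ and $(F',k_0')$ are. If $k_0$ is infinite,
every isomorphism of the groups is induced by an isomorphism of the
pairs. In particular, for $n\ge1$ the group
$\Aut(\overline{\Q(t_1,\dots,t_n)})$ has trivial centre, and all its
automorphisms are inner.
\end{cor}
\begin{proof}
Apply Theorem \ref{semilinear}, with $k$ and $k'$ the algebraic closures
of $k_0$ and $k_0'$. The decomposition used in Lemma \ref{scale} shows
that a profinite group has no non-trivial homomorphism to $\Z$. So $\nu$
is trivial on $\Aut(F/k_0(x_1,\dots,x_n))$, where $x_1,\dots,x_n$ is a
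transcendence basis, as well as on $G^\circ$. The common fixed field of
these two groups is $k_0$, whence $k_0'\subseteq\sigma(k_0)$. The same
argument for $\lambda^{-1}$ gives equality. Consequently each $\nu(h)$
fixes $k_0'$ pointwise, and so it is trivial if $k_0$ is infinite. The
statement on the centre follows from Lemma \ref{central}.
\end{proof}

{\sc Remarks.} 1. In Theorem \ref{main} one cannot let both $H$ and $H'$
be arbitrary open subgroups. For $n=1$ all the groups $U_L$ are free
profinite of rank $|k|$ (see the introduction of \cite{Lu}).

2. Nor can one omit the assumption that $H'$ is open. Let $k=\mathbb C$,
and let $k^*\subset F^*$ be the ultrapowers with respect to a
non-principal ultrafilter on $\mathbb N$. The group $G$ acts on $F^*$,
fixes $k^*$, and preserves the algebraic closure $F_1$ of $Fk^*$. The
field $F_1$ has transcendence degree $n$ over $k^*\cong\mathbb C$, so we
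obtain an injective homomorphism $G\to\Aut(F_1/k^*)\cong G$. Let
$x\in F-k$. In any function field containing $x$, the elements $x-j$ for
large $j\in\mathbb N$ are independent modulo squares. So the stabilizer
of $(\sqrt{x-j})_j\in F_1$ is not open, and this endomorphism of $G$ is
not even continuous.

3. The twist in Theorem \ref{semilinear} does occur if $p>1$. Let
$\chi:G\to\Q_{>0}^\times$ be the modulus of $G$. Then
$(g,\Fr^m)\mapsto(g,\Fr^{m+\operatorname{ord}_\ell\chi(g)})$ is an
automorphism of $H=G\times\Fr^\Z$ with $\nu\ne1$.

\end{document}
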